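\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\e}{\mathbf e}
\newcommand{\p}{\mathsf p}
\newcommand{\Sym}{\operatorname{Sym}}

\title{A Gross--Kohnen--Zagier theorem in genus two\\ for families of abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that special cycles of any codimension and with any coefficients on modular families of abelian surfaces are, modulo rational equivalence, the Fourier coefficients of vector valued Siegel modular forms. On Siegel threefolds, special curves with regular coefficients span a multiplicity free Hecke module whose constituents have root number $-1$. On Hilbert modular surfaces, special cycles of codimension two and non-parallel weight vanish.
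\end{abstract}

\section{Introduction}

Beilinson and Bloch predict that the homologically trivial cycles on a smooth projective variety over a number field form a group whose rank is the order of vanishing of an $L$-function. Modular families of abelian surfaces carry infinitely many such cycles over a single number field, so these cycles ought to satisfy many rational equivalences. Sreekantan \cite{Sr} found relations among the codimension two Heegner cycles over a Shimura curve, as boundaries of Collino's higher Chow cycles. He asked whether such relations could show that the cycles are coefficients of a modular form, as Heegner points are \cite{GKZ}. We study this question for special cycles of every codimension on every fibre power of the family.

Let $A\to X$ be the universal abelian surface over a modular or Shimura curve, a Hilbert modular surface, a product of two modular curves, or a Siegel threefold, with any neat level structure. The base is not compactified. The transcendental part of $H^2$ of a very general fibre is a quadratic space $V$ of signature $(n,2)$, where $n=\dim X$. The representation of $O(V)$ attached to a partition $\lambda$ gives a relative Chow motive $\V_\lambda$, and $CH^r(X,\V_\lambda)$ is a direct summand of $CH^{r+|\lambda|}(A^{|\lambda|})\otimes\C$, the power being taken over $X$. Over the locus where $r$ vectors of $V$ become divisor classes, one can form products of these divisors. Summing over vectors with moment matrix $T$, weighted by a Schwartz function $\varphi$, gives the \emph{special cycle}
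\[
Z_\lambda(T,\varphi)\in CH^r(X,\V_\lambda)\otimes S_\lambda(\C^r),
\]
where $S_\lambda$ is the Schur functor. The definitions are in Section 2.

\begin{thm}\label{A}
For every $r\ge1$ and every partition $\lambda$ with at most $r$ parts, the series
\[
\Phi_\lambda(\tau,\varphi)=\sum_{T\ge0}Z_\lambda(T,\varphi)\,q^T
\]
is a holomorphic Siegel modular form of genus $r$ and weight $S_\lambda\otimes\det^{1+n/2}$ with values in $CH^r(X,\V_\lambda)$, transforming in $\varphi$ by the Weil representation. It is a cusp form if $\lambda_r>0$. In particular, for each $\varphi$ the cycles $Z_\lambda(T,\varphi)$ span a space of finite dimension.
\end{thm}

The case $r=2$, $\lambda_2>0$ has two consequences. The first is an analogue for $GSp_4$ of the theorem that Heegner points lie on a line.

\begin{thm}\label{B}
Let $\lambda=(a,b)$ with $a>b>0$. Let $\mathcal Z_\lambda$ be the representation of $PGSp_4(\A_f)$ spanned by the components of the special cycles in $\varinjlim CH^2(X,\V_\lambda)$, the limit being over Siegel threefolds of all levels. Then $\mathcal Z_\lambda$ is a direct sum of irreducible representations, each occurring once. Each is the finite part of a cuspidal automorphic representation whose spinor $L$-function has root number $-1$.
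\end{thm}

Thus special cycles contribute at most one dimension for each automorphic representation, and contribute only if its $L$-function vanishes at the centre. On a Hilbert modular surface the corresponding cycles have no cuspidal $H^3$ to map to, and one expects them to vanish.

\begin{thm}\label{C}
Let $X$ be a Hilbert modular surface of a real quadratic field. Let $\lambda=(a,b)$ with $a\ge b>0$, so that the Hilbert weight $(a+b+2,a-b+2)$ is not parallel. Then every special cycle in $CH^2(X,\V_\lambda)$ is zero.
\end{thm}

Theorems \ref{B} and \ref{C} use Arthur's classification; Theorem \ref{A} does not. All three concern special cycles only. We prove neither that the full Chow group has finite rank nor that any special cycle is nonzero.

The relations come from elliptic K3 surfaces. A Weierstrass model lies in a plane bundle over $\PP^1$. Sections of that bundle cut out zero-cycles of constant class, and this family of zero-cycles degenerates when a section lies on the surface. The localization sequence converts the degeneration into relations among Noether--Lefschetz divisors with coefficients of degree $k$. We do not compute these relations. We show only that they leave at most about $k/9$ independent classes. Since $1/9<2/12$, multiplication by theta series of $E_8$ forces the restrictions to $X$ to be modular. Formal Fourier--Jacobi series then give all codimensions.

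Modularity in cohomology is due to Funke and Millson \cite{FM}. In the Chow group the case $\lambda=0$ is the work of Borcherds \cite{Bo}, W.~Zhang \cite{Zh}, and Bruinier and Westerholt-Raum \cite{BR}. Higher weight Heegner cycles have been studied through heights and auxiliary quotients in \cite{Ze,BEY,Qi}. Recently Du \cite{Du} proved their modularity in the Chow group over $X_0(N)$, using graphs of isogenies and Kummer surfaces. We need the case $r=1$ at all levels and over all the bases above, so we prove it in full. We know of no published result in the Chow group with $r\ge2$ and $\lambda\ne0$.

Several ideas are borrowed. Section 3 is a version in families of arguments of Bloch and Srinivas \cite{BS} and Beauville and Voisin \cite{BV}. Pandharipande and Yin \cite{PY} obtain relations among Noether--Lefschetz classes from spaces of curves by a different method. The passage to a unimodular lattice is the embedding trick of \cite{Bo,HM}, and Section 6.1 follows \cite{Zh,BR}. The signs behind Theorems \ref{B} and \ref{C} are instances of Kudla's notion of incoherence \cite{Ku2}.

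Section 2 fixes the notation. Section 3 studies classes built from divisors, and Section 4 constructs the relations. Section 5 transfers them to abelian surfaces and settles $r=1$. Section 6 proves the three theorems and gives examples.

\section{Preliminaries}

We work over $\C$. Chow groups have rational coefficients, extended to $\C$ when modular forms appear. We write $\e(t)=e^{2\pi it}$ and $q^T=\e(\operatorname{tr}T\tau)$. On $H^2$ of a surface, $(x,y)$ is \emph{minus} the cup product and $Q(x)=(x,x)/2$.

\subsection{Chow groups with coefficients}

Let $Y\to B$ be a smooth proper family of surfaces over a smooth base, $\p\in CH^2(Y\times_BY)$ a self-transpose relative projector, and $\V=(Y,\p)(1)$. For $T$ smooth with a map to $B$, put $CH^i(T,\V^{\otimes j})=\p^{\otimes j}CH^{i+j}(Y_T^j)$ and
\[
R^i(T)=\bigoplus_{j\ge0}CH^i\bigl(T,\Sym^j(\V^{\oplus r})\bigr).
\]
We call $i$ the codimension and $j$ the degree. Exterior product over $T$ makes $R(T)=\bigoplus R^i(T)$ a commutative $CH^*(T)$-algebra. Pullback, proper pushforward, localization and the projective bundle formula are inherited from Chow groups.

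We write elements of $R(T)$ as polynomials in formal vectors $z_1,\dots,z_r$. A divisor class $x$ on $Y_T$ gives elements $(x,z_a)\in R^0(T)$ of degree one, namely $\p x$ in the $a$-th copy of $\V$. The cycle $-\p\in CH^0(T,\V^{\otimes2})$ gives elements $(z_a,z_b)$ of degree two. Let $\bar R(T)$ be the quotient by the ideal that these generate. In Sections 2.4 to 5 we take $r=1$ and write $z=z_1$.

\subsection{Families of abelian surfaces}

Let $H=\Z^4$, oriented, and let $V\subset\bigwedge^2H_\Q$ have signature $(n,2)$, with $0\le n\le3$. Let $\mathbb D$ be a component of the space of oriented negative planes in $V_{\mathbb R}$. A point of $\mathbb D$ makes $H$ the first cohomology of an abelian surface, whose divisor classes are the vectors orthogonal to the plane. A neat congruence subgroup $\Gamma\subset\operatorname{Spin}(V)\cap SL(H)$ gives an abelian scheme $A\to X=\Gamma\backslash\mathbb D$. For $n\ge1$ these are the families of the introduction.

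We represent a N\'eron--Severi class by the symmetric divisor class that is trivial along the zero section. Let $\p$ be the projector $\pi_2$ of \cite{DM} minus $\sum d_i\times d_i'$, where $d_i,d_i'$ are bases of $V^\perp$ dual for the cup product. For connected $T$, a class in $\p\operatorname{Pic}(A_T)_\Q$ is determined by its cohomology class on one fibre.

The motive $\V$ is evenly finite dimensional \cite{Kn}, of dimension $n+2$. So $\bigwedge^{n+3}\V=0$, and an endomorphism of $\V$ that is zero on the cohomology of the fibres is nilpotent \cite[\S9.1]{AK}. By \cite[\S9]{De} there is a tensor functor from representations of $O_{n+2}(\C)$ to Chow motives over $X$ with complex coefficients that takes the standard representation to $\V$. Let $\V_\lambda$ be the image of the traceless tensors of type $\lambda$. The classical description of harmonic polynomials gives
\begin{equation}\label{harm}
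\bar R^i(X)_\C=\bigoplus_\lambda CH^i(X,\V_\lambda)\otimes S_\lambda(\C^r).
\end{equation}

\subsection{Special cycles}

Let $\kappa\in CH^1(X)$ be the class of the line bundle $H^{2,0}$. Suppose that $\mathbf x\in V^r$ spans a positive definite space $U$, possibly zero. The family attached to $V\cap U^\perp$ and the stabilizer of $\mathbf x$ has a base $X_U$, with a finite map $\iota_{\mathbf x}:X_U\to X$. The $x_a$ are divisor classes over $X_U$. Let $\varphi$ be a Schwartz function on $V(\A_f)^r$, and take $\Gamma$ small enough to fix it. Define
\begin{equation}\label{Phi}
\Phi(\tau,z;\varphi)=\sum_{\mathbf x\bmod\Gamma}\varphi(\mathbf x)\,
\iota_{\mathbf x*}\Bigl(\e\bigl(\textstyle\sum_a(x_a,z_a)\bigr)(-\kappa)^{r-\dim U}\Bigr)q^{Q(\mathbf x)},
\end{equation}
where $Q(\mathbf x)=\frac12((x_a,x_b))$. In each degree this is a formal series with coefficients in $R^r(X)_\C$, compatible with change of $\Gamma$. Its $\lambda$-component in \eqref{harm} is $\Phi_\lambda$. For $\lambda=0$ it is Kudla's series \cite{Ku1}.

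For an even lattice $\Lambda\subset V$, let $\Phi_\Lambda$ be the vector of the series \eqref{Phi} attached to the cosets in $(\Lambda^\vee/\Lambda)^r$. Let $\rho_\Lambda$ be the Weil representation of $Mp_{2r}(\Z)$, normalized to be the type of the theta series in the case of a positive definite lattice. The transformation law in Theorem \ref{A} is that, with coefficients in $\bar R^r(X)_\C$,
\begin{equation}\label{law}
\Phi_\Lambda\bigl(\gamma\tau,z(c\tau+d)^{-1}\bigr)=\det(c\tau+d)^{1+n/2}\rho_\Lambda(\gamma)\Phi_\Lambda(\tau,z),
\end{equation}
where $(c,d)$ is the lower block row of $\gamma$. Convergence and \eqref{law} are understood in each degree, after applying any linear functional to the coefficients. Since spaces of modular forms have finite dimension, so does the span of the coefficients.

\subsection{Elliptic K3 surfaces}

A general reference is \cite{Hu}. Let $\M$ be the moduli stack of K3 surfaces with an elliptic fibration and a section. It is a smooth, non-separated Deligne--Mumford stack of finite type and dimension $18$; we use the Chow groups of \cite{Vi}. Let $\cS\xrightarrow{\pi}\cC\to\M$ be the universal fibration, $O$ the zero section and $F$ the class of a fibre of $\pi$. On each surface, $\langle O,F\rangle^\perp$ is even unimodular of signature $(18,2)$.

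The divisor $2O$ defines a map $g:\cS\to\mathbb F$ of degree two to a $\PP^1$-bundle over $\cC$. It is finite away from the singular fibres of $\pi$. Its branch divisor is the disjoint union of $g(O)$ and a trisection, and $g^*[g(O)]=2[O]$. The divisor $3O$ maps $\cS$ onto its Weierstrass model in the bundle of lines in $\cE=(\pi_*\mathcal O(3O))^\vee$. This model is defined by a cubic form $\Theta:\Sym^3\cE\to\mathcal N$. On each fibre of $\cC\to\M$,
\[
\cE\simeq\mathcal O\oplus\mathcal O(4)\oplus\mathcal O(6),\qquad\mathcal N\simeq\mathcal O(12).
\]
A surface with irreducible fibres is isomorphic to its Weierstrass model.

We apply Section 2.1 with $\p=\Delta_\cS-\frac12(g\times g)^*\Delta_{\mathbb F}$. This acts as $1-\frac12g^*g_*$ and projects the cohomology of each surface onto $\langle O,F\rangle^\perp$. For $m\ge1$, the stack of pairs $(S,x)$, with $x\in\langle O,F\rangle^\perp$ a divisor class and $Q(x)=m$, is smooth of dimension $17$ and is finite and unramified over $\M$. Let
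\[
Z_k(m)\in R^1(\M)
\]
be the pushforward of $(x,z)^k$. It is zero for odd $k$. Let $P_k(m)$ be the part coming from primitive $x$, and $Y(m)\subset\M$ the divisor over which a primitive $x$ exists. Then $Z_k(m)=\sum_{t^2\mid m}t^kP_k(m/t^2)$. The monodromy group is transitive on primitive vectors of given norm, so $Y(m)$ is irreducible by the Torelli theorem. A very general surface in $Y(m)$ has Picard lattice $\langle O,F\rangle\oplus\Z x$.

\section{Divisorial classes and the localization sequence}

On a high power of a surface we cannot tell from its cohomology class that a cycle is a product of divisors. We therefore keep track of this property throughout.

\subsection{Divisorial classes}

Let $T$ be a smooth stack with a map to $\M$, and let $Y\subset T$ be closed. Let $D_Y(T)\subset R(T)$ be the span of the classes
\[
\rho_*\bigl((x_1,z)\cdots(x_j,z)\bigr),\qquad j\ge0,
\]
where $T'$ is smooth and connected, $\rho:T'\to T$ is proper and representable with image in $Y$, and the $x_i$ are divisor classes on $\cS_{T'}$. We call the elements of $D_T(T)$ \emph{divisorial}.

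Proper representable pushforward preserves divisorial classes and takes supports to their images. Moreover $h^*D_Y\subset D_{h^{-1}Y}$ for a map $h$ of smooth stacks, and $D_YD_{Y'}\subset D_{Y\cap Y'}$. Indeed, refined pullback commutes with multiplication by divisor classes, and one can resolve the components of a cycle representing $h^![T']$.

A nonzero generator of positive degree lies over some $Y(m)$, because $\p x_1\ne0$. A generator in $R^1(\M)$ of even degree $k>0$ lying over $Y(m)$ is a multiple of $P_k(m)$. To see this, factor $\rho$ through the power of the relative Picard space that classifies integral multiples of the $x_i$. The components of this space are finite over $\M$, so the class is zero unless $\rho$ is generically finite onto $Y(m)$. In that case all the $\p x_i$ are multiples of one primitive class.

\begin{lem}\label{loc}
Let $\zeta\in R^1(T)$ have degree one, so that $\zeta\in CH^2(\cS_T)$.
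\begin{enumerate}
\item If $\zeta$ vanishes outside a nowhere dense closed subset $Y$, then $\zeta=\sum_E\iota_{E*}(x_E,z)$, where $E$ runs through resolutions of the components of $Y$ of codimension one.
\item If $\zeta$ restricts to zero in $CH_0(\cS_t)$ for all $t\in Y$, then $\zeta D_Y(T)\subset D_Y(T)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the localization sequence writes $\zeta$ as a sum of divisors on the $\cS_E$ and of a class pulled back from $T$. The projector kills the latter. For (2), pull $\zeta$ back to the source $T'$ of a generator. By \cite{BS}, applied to a finite cover of an open substack, it vanishes over a dense open subset of $T'$. Now use (1) and the projection formula.
\end{proof}

\subsection{The universal point}

Regard the first factor of $\cS\times_\M\cS$ as the base. Then $\p$ becomes a class $\xi\in R^1(\cS)$ of degree one. Its restriction over a point $t$ of a surface $S$ is $[t]-\frac12g^*g_*[t]$, and its integral over a curve $C\subset S$ is $([C],z)$. We have $g_*\xi=0$. Since $2[O]$ comes from $\mathbb F$, it follows that $\xi|_O=0$. The pushforward of $\xi^2$ to $\M$ is $-(z,z)$.

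Let $\Sigma\subset\cS$ be the union of the singular fibres of $\pi$ and the ramification locus of $g$. For $t\in\Sigma$ the restriction of $\xi$ over $t$ is zero. This is clear for a ramification point on a smooth fibre, and any point of a singular fibre is joined to such a point of $O$ by a chain of rational curves. So $\xi D_Y\subset D_Y$ for every closed $Y\subset\Sigma$. Let $f\in CH^1(\cC)$ be $1/24$ of the discriminant divisor. It has degree one on the fibres, and its pullback to $\cS$, also written $f$, lies in $D_\Sigma$.

\begin{prop}\label{square}
There is an integer $m_0\ge2$ with the following property. In $\bar R(\cS)$, every element of the ideal $(\xi^2,\xi f)$ of $\Q[\xi,f]$ is represented by a divisorial class supported over $Y_0=\bigcup_{m\le m_0}Y(m)$.
\end{prop}

\begin{proof}
We know that $\xi f\in D_\Sigma$. We claim that $\xi^2\in D_\Sigma$ modulo $(z,z)$.

Let $\widetilde\cS$ resolve the closure of the graph of inversion on the smooth fibres of $\pi$, with projections $u,v$ to $\cS$ that are isomorphisms away from the singular fibres. This closure and the diagonal are the only components of $\cS\times_{\mathbb F}\cS$ of dimension $20$, since reducible fibres occur only over a divisor of $\M$. Hence $g^*g_*=1+u_*v^*$. As $g_*\xi=0$, the class $\zeta=u^*\xi+v^*\xi$ vanishes outside $u^{-1}\Sigma$. By both parts of Lemma \ref{loc},
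\[
v^*\xi^2-u^*\xi^2=\zeta(\zeta-2u^*\xi)\in D_{u^{-1}\Sigma}.
\]
Therefore $g^*g_*\xi^2-2\xi^2\in D_\Sigma$.

Let $\beta\in CH^1(\mathbb F)$ be the class of the trisection. The class $g_*\xi^2$ restricts to zero on $g(O)$, because $\xi|_O=0$. So the projective bundle formula gives $g_*\xi^2=\frac13\beta\cdot\pi_*\xi^2$. The pushforward of $\pi_*\xi^2$ to $\M$ is $-(z,z)$. Hence, modulo $(z,z)$, the class $\pi_*\xi^2$ is the pullback of the pushforward of $\xi^2f$ to $\M$, and is divisorial. Since $g^*\beta\in D_\Sigma$, the claim follows.

The expressions obtained for $\xi^2$ and $\xi f$ involve finitely many generators of positive degree. Choose $m_0$ so that they all lie over $Y_0$. The group of divisorial classes supported on the part of $\Sigma$ over $Y_0$ is stable under multiplication by $\xi$ and by $f$.
\end{proof}

\section{Relations on the moduli of elliptic K3 surfaces}

\begin{thm}\label{rel}
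Let $k\ge2$ be even, $m>m_0$ and $k\le9m-5$. In $\bar R^1(\M)$ the class $Z_k(m)$ is a linear combination of the $Z_k(m')$ with $m'<m$.
\end{thm}

It is enough to prove this with $P_k$ in place of $Z_k$.

\subsection{Construction of a family of zero-cycles}

Put $d=3(m-2)$ and $N=3d+12=9m-6$. Let $\PP\to\M$ parametrize the invertible subsheaves of $\cE$ of degree $-d$. Its fibres are the projective spaces of sections $s$ of $\cE(d)$. They have dimension $N$, and $\Theta(s)$ is a section of a line bundle of the same degree $N$.

Let $\PP^\circ\subset\PP$ be the open set where the surface has irreducible fibres, $s$ vanishes nowhere, and $\Theta(s)$ has $N$ simple zeros. Since $\cE(d)$ is globally generated, Bertini's theorem shows that $\PP^\circ$ meets the fibre over every surface with irreducible fibres. For $s\in\PP^\circ$ the curve defined by $s$ meets the surface in $N$ distinct points. Their orderings form an \'etale cover $\cL^\circ\to\PP^\circ$.

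Let $\cL$ resolve the closure of $\cL^\circ$ in $\PP\times_\M\cS^N$, so that the complement of $\cL^\circ$ is a union of smooth divisors. It is proper over $\M$, of dimension $18+N$. Let $h:\cL\to\PP$ and $t_i:\cL\to\cS$ be the projections, and put
\[
\xi_i=t_i^*\xi,\qquad f_i=t_i^*f,\qquad\mu=\xi_1+\dots+\xi_N.
\]
Everywhere on $\cL$, the vector $s(\pi t_i)$ lies in the line of $\cE$ determined by $t_i$.

\subsection{Computation of the boundary}

Over $\PP^\circ$, the $N$ points form the zero scheme of the map from the universal subsheaf to the rank two bundle $\pi^*\cE/\mathcal O(-3O)$. Their class is a second Chern class. It is a polynomial in $[O]$ and classes from $\PP^\circ\times_\M\cC$, so $\p$ kills it. Thus $\mu$ vanishes on $\cL^\circ$, and Lemma \ref{loc} gives
\begin{equation}\label{mu}
\mu=\sum_E\iota_{E*}(x_E,z),
\end{equation}
where $E$ runs through the boundary divisors. In particular $\mu$ is divisorial.

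In $\Q[[\xi,f]]$ we have $1+\xi+f=\exp(\xi)(1+f)(1+\nu)$ with $\nu\in(\xi^2,\xi f)$. By Proposition \ref{square},
\[
\prod_{i=1}^N(1+\xi_i+f_i)\equiv\exp(\mu)\prod_{i=1}^N(1+f_i)
\]
modulo $(z,z)$ and divisorial classes supported over $Y_0$. The left side has no term of codimension $N+1$. Let $\eta$ be the elementary symmetric function of the $f_i$ of degree $N+1-k\ge0$. Take the part of codimension $N+1$ and degree $k$, and push it forward along $\varpi:\cL\to\M$. We get
\begin{equation}\label{push}
\varpi_*(\mu^k\eta)\in\sum_{m'\le m_0}\Q\,P_k(m')\qquad\text{in }\bar R^1(\M).
\end{equation}

\subsection{Computing the leading coefficient}

Now expand $\mu^k$ by \eqref{mu}. This writes $\varpi_*(\mu^k\eta)$ as a finite sum $\sum c_{m'}P_k(m')$. Theorem \ref{rel} will follow from \eqref{push} once we show that $c_{m'}=0$ for $m'>m$ and $c_m\ne0$.

A divisor $E$ dominating $\M$ has $x_E=0$, so only the divisors with image $Y(m')$ contribute to $c_{m'}$. Fix $m'\ge m$. Take a general smooth curve $T$ in an \'etale chart of $\M$, meeting $Y(m')$ transversally at a very general point $b$, and shrink it around $b$. By Bertini's theorem $\cL_T$ is smooth. Let $x$ generate the orthogonal complement of $O$ and $F$ in $\operatorname{Pic}(\cS_b)$. On each boundary component $E$ of $\cL_T$ over $b$ write $\p x_E=a_Ex$, and put $G=\sum a_EE$. Then $2c_{m'}$ is the intersection number $G^k\eta$ on $\cL_T$. The factor $2$ arises because $P_k(m')$ counts both $\pm x$.

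The surface $\cS_b$ has irreducible fibres, since $m'\ge2$. So $h$ maps the support of $G$ to a proper closed subset of $\PP_b$, which has codimension at least two in $\PP_T$. By the negativity lemma \cite[Lemma 3.39]{KM}, applied to the Stein factorization of $h$, a divisor with this property is determined by its degrees on the curves contracted by $h$. For such a curve $C$ over $s\in\PP_b$, integrating \eqref{mu} gives
\begin{equation}\label{deg}
(G\cdot C)\,x=\p\sum_it_{i*}[C].
\end{equation}
Each $t_i(C)$ is a point, a fibre of $\pi$ over a zero of $s$, or the section of $\cS_b$ defined by $s$. The last can occur only if $\Theta(s)=0$.

The sections of $\cS_b$ have classes $O+l^2m'F+lx$ with $l\in\Z$. The $l$-th has intersection number $l^2m'-2$ with $O$, so it defines a line subbundle of $\cE$ of degree $-3(l^2m'-2)$. This contains a subsheaf of degree $-d$ only if $l^2m'\le m$. If $m'>m$, only $l=0$ occurs. Then \eqref{deg} is always zero, so $G=0$ and $c_{m'}=0$.

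Let $m'=m$. The sections with $l=\pm1$ give two points $s_\pm\in\PP_b$, represented by nowhere vanishing sections of $\cE(d)$. They are isolated zeros of $s\mapsto\Theta(s)$ on $\PP_T$. Indeed, a nearby zero is a section in the same homology class, the class $x$ is algebraic only at $b$, and a section is determined by its class.

We may assume that $\cC_T=\PP^1\times T$ and that $f$ is the class of a constant section. On $\cL_T$ the binary form $\Theta(s)$ is divisible by the form with roots $\pi t_1,\dots,\pi t_N$. So its coefficients generate the ideal of an effective Cartier divisor $B$, whose class is $-\sum f_i$ plus a class from $\PP_T$. Let $B_\pm$ be the part of $B$ over $s_\pm$. For a curve $C$ over $s_\pm$, equation \eqref{deg} reads
\[
G\cdot C=\pm\textstyle\sum_if_i\cdot C=\mp B_\pm\cdot C,
\]
while $G\cdot C=0$ for the other contracted curves. Hence $G=B_--B_+$. Since $f_i^2=0$, we have $(N+1-k)!\,\eta=(\sum f_i)^{N+1-k}$, which restricts on $B_\pm$ to $(-B_\pm)^{N+1-k}$. As $k$ is even,
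\[
(N+1-k)!\;G^k\eta=-\sum_\pm(-1)^NB_\pm^{N+1}.
\]
Each summand is $N!$ times the Samuel multiplicity at $s_\pm$ of the ideal generated by the coefficients of $\Theta(s)$. Both are positive, so $c_m\ne0$. This proves Theorem \ref{rel}. \qed

\medskip
For $k\ge1$, let $\cA_k$ be the space of formal series $\sum_{m\ge1}\ell(Z_k(m))q^m$, where $\ell$ runs through the linear functionals on $\bar R^1(\M)_\C$. Theorem \ref{rel} gives
\begin{equation}\label{bound}
\dim\cA_k\le\max\bigl(m_0,(k+5)/9\bigr).
\end{equation}

\section{Relations between special divisors}

\subsection{Pulling back the relations}

Let $A\to X$ be as in Section 2.2, with $n\ge1$. For rational $c>0$ let $V(c)$ denote $V$ with the form $cQ$. Call $L$ \emph{admissible} if it is an even unimodular lattice in $V(c)\oplus W$, for some $c$ and some positive definite $W$, and no $x\in L\cap V$ has $cQ(x)=1$. We shrink $\Gamma$ so that it preserves $L$, acting trivially on $W$.

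\begin{lem}\label{transfer}
Let $L$ be admissible of rank $20$. There is a map $X\to\M$ under which $\langle O,F\rangle^\perp$ pulls back to the variation of Hodge structure $L$. There is a relative correspondence $\mathsf c=\p_A\mathsf c\,\p_\cS$ from $\cS_X$ to $A$ that induces the projection $L_\Q\to V$ and satisfies $\mathsf c\,\mathsf c^t=c^{-1}\p_A$.
\end{lem}

\begin{proof}
In this proof dots and squares refer to the cup product. The sum $\langle O,F\rangle\oplus L$ is the K3 lattice. Suppose that a class of square $-2$ is of type $(1,1)$ at some point of $\mathbb D$. Its projection to $\langle O,F\rangle_\Q\oplus W$ lies in a fixed lattice, has square at least $-2$, and is nonzero by admissibility. Such vectors define a locally finite set of walls in the positive cone. Choose a rational class in a chamber whose closure contains $H_0=O+3F$. The Torelli theorem, surjectivity of the period map and Borel's algebraicity theorem give a smooth projective family of K3 surfaces over $X$ on which this class is ample \cite[Ch.~6]{Hu}. On each surface $H_0$ is nef.

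A class $aO+bF+v$ of square $-2$, with $v\in L$ algebraic and $a<0$, has $a(b-a)\ge-1$. So its degree $a+b$ against $H_0$ is negative, and it is not effective. Hence $F$ is nef and defines an elliptic fibration. The effective class $O$ contains a section $O+bF+v$, where $2b=-v^2\ge0$. Comparing degrees against $H_0$ gives $b=0$, and so $v=0$. This gives the map to $\M$.

At a very general point, the transcendental cohomology of the K3 surface is $V(c)$. It is Hodge isometric to that of the Kummer surface of a suitable abelian surface isogenous to the fibre of $A$, since an isogeny scales the form by its degree and the Kummer construction scales it by $2$. A rational Hodge isometry between the transcendental parts of K3 surfaces of Picard number at least $11$ is algebraic \cite{Mu}. So the projection $L_\Q\to V$ is algebraic at a very general point. Spread the cycle out over a generically finite cover, take its normalized trace and its closure, and compose with the projectors. We obtain $\mathsf c$ with $\mathsf c\,\mathsf c^t=c^{-1}(\p_A+\nu)$, where $\nu=\nu^t$ is zero on the cohomology of the fibres. By Section 2.2, $\nu$ is nilpotent. Replace $\mathsf c$ by $(\p_A+\nu)^{-1/2}\mathsf c$.
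\end{proof}

For $x\in V$ put $[x]_j=\iota_{x*}(x,z)^j$ if $Q(x)>0$. Put $[0]_0=-\kappa$, and $[x]_j=0$ in all other cases. Given a functional $\ell$ on $\bar R^1(X)_\C$, an admissible $L$ of any rank, and a harmonic polynomial $P$ of degree $a$ on $W$, define
\[
\Psi_{L,P}=\sum_{x+y\in L\bmod\Gamma}\ell([x]_j)\,P(y)\,q^{cQ(x)+Q(y)}\qquad(x\in V,\ y\in W).
\]
When $\Gamma$ has to be shrunk we compose $\ell$ with the normalized trace.

\begin{lem}\label{inA}
If $L$ has rank $20$ and $j+a\ge1$, then $\Psi_{L,P}\in\cA_{j+a}$.
\end{lem}

\begin{proof}
The divisor of $\M$ where $x+y$ is algebraic is cut out by the period of $x+y$. It pulls back to the reduced divisor where $x$ is algebraic if $x\ne0$, and contributes the excess class $-\kappa$ if $x=0$. So $Z_k(m)$ pulls back to the sum of these classes with coefficients $(x+y,z)^k$, over the vectors of norm $m$ modulo $\Gamma$.

We may assume that $P(y)=(y,w)^a$ with $w\in W_\C$ isotropic, since these polynomials span the harmonic ones. The correspondence $\mathsf c$ and pairing with the divisor class $w$ give a ring homomorphism from the ring $R(X)_\C$ of the K3 family to $R(X)_\C[t]$ for $A$. It commutes with pushforward and takes $(x+y,z)$ to $(x,z)+t(y,w)$. It takes $(z,z)$ to $c^{-1}(z,z)$, by Lemma \ref{transfer} and because $\mathsf c(w)=0$ and $(w,w)=0$. So it descends to $\bar R$. Apply it to the pullback of $Z_{j+a}(m)$, take the coefficient of $t^a$, and apply $\ell$.
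\end{proof}

\subsection{Modularity in codimension one}

Write $S_k$ for the cusp forms of weight $k$ on $SL_2(\Z)$, and $E_4,E_6$ for the Eisenstein series. We use two known results. First, Theorem \ref{A} holds for $r=1$ and $\lambda=0$ \cite{Bo,Mc}. Second, for $a>0$ the theta series of the lattice $E_8$ with harmonic polynomials of degree $a$ span $S_{a+4}$ (\cite{Wa}; see also \cite{Mue}).

\begin{prop}\label{scalar}
Let $L\subset V\oplus W$ be even unimodular of signature $(10,2)$, with $Q(L\cap V)\subset2\Z$. For $j\ge1$ we have $\Psi_{L,P}\in S_{6+j+a}$.
\end{prop}

\begin{proof}
Write $\Psi=\Psi_{L,P}$. We may assume that $\Psi\ne0$, and then $j+a$ is even. Lemma \ref{inA}, applied to $L\oplus E_8$, gives
\[
\Psi\cdot S_{k+4-j-a}\subset\cA_k\qquad(k>j+a).
\]
Apply the same reasoning to a compact Shimura curve, with $j=0$, $P=1$ and $\ell=\deg$. In that case the series is a modular form of level one and weight $6$ with constant term $-\deg\kappa\ne0$. Hence
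\[
E_6\cdot S_{k+4}\subset\cA_k.
\]
For large even $k$ both subspaces have dimension $k/12+O(1)$. By \eqref{bound} they have a nonzero element in common. So $\Psi$ is the expansion of a meromorphic modular form of weight $6+j+a$.

Suppose that $\Psi$ has a pole. Let $p$ be an odd prime. Let $L'$ run through the preimages in $L$ of the maximal isotropic subspaces of $L/pL$. With the form $Q/p$, each $L'$ is admissible. By Witt's theorem, the number of $L'$ containing a vector $v\notin pL$ with $p\mid Q(v)$ is a positive constant $n_p$. Therefore
\[
n_p^{-1}\sum_{L'}\Psi_{L',P}(\tau)=\frac1p\sum_{b\bmod p}\Psi\Bigl(\frac{\tau+b}p\Bigr)+c_p\Psi(p\tau)
\]
for some constant $c_p$. By Lemma \ref{inA} all these series lie in the finite dimensional space $E_4^{-1}\cA_{j+a}$. Each converges near $q=0$, so they converge on a common disc. Let $\tau_0$ be a pole of $\Psi$ with the largest imaginary part. For large $p$, no point $\tau_0+b/p$ with $p\nmid b$ is a pole. Then the right side has a pole at $p\tau_0$, and we get a contradiction as $p\to\infty$.
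\end{proof}

\begin{prop}\label{one}
Theorem \ref{A} holds for $r=1$.
\end{prop}

\begin{proof}
We treat the part of degree $j\ge1$. It suffices to consider lattices $\Lambda\subset V$ with $Q(\Lambda)\subset2\Z$. Since $\Lambda$ has rank at most $5$, it embeds primitively in an even unimodular lattice $L$ of signature $(10,2)$ \cite[Cor.~1.12.3]{Ni}. Let $\Lambda'$ be the orthogonal complement. It is positive definite of rank $10-n$, and its discriminant form is opposite to that of $\Lambda$. Up to a constant,
\begin{equation}\label{pair}
\Psi_{L,P}=\langle\phi,\theta_P\rangle,
\end{equation}
where $\phi$ is $\ell$ applied to the degree $j$ part of $\Phi_\Lambda$, and $\theta_P$ is the vector valued theta series of $\Lambda'$. The latter has weight $5-n/2+a$ and type $\rho_\Lambda^\vee$.

For each $\tau_0$ the vectors $\theta_P(\tau_0)$ span the whole space. Otherwise there would be a nonzero function $y\mapsto c_y$ on $\Lambda'^\vee/\Lambda'$ such that
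\[
\vartheta(w)=\sum_{y\in\Lambda'^\vee}c_y\,\e\bigl(\tau_0Q(y)+(y,w)\bigr)
\]
vanishes for all isotropic $w$. This is a nonzero theta function on the abelian variety $\Lambda'_\C/(\Lambda'+\tau_0\Lambda')$. There are countably many proper abelian subvarieties, and the isotropic cone is irreducible and lies in no hyperplane. So some isotropic line has Zariski dense image, a contradiction.

Solve \eqref{pair} for $\phi$ by Cramer's rule. By Proposition \ref{scalar}, $\phi$ is the expansion of a meromorphic form of weight $1+n/2+j$ and type $\rho_\Lambda$. The denominator can be chosen nonzero at any given point, so the form is holomorphic. Its expansion has only positive exponents.
\end{proof}

We shall need the transformation law before dividing by $(z,z)$.

\begin{prop}\label{jacobi}
Let $r=1$ and $0\le n\le3$. With coefficients in $R^1(X)_\C$,
\[
\Phi_\Lambda\Bigl(\gamma\tau,\frac z{c\tau+d}\Bigr)=(c\tau+d)^{1+n/2}\,\e\Bigl(\frac{c\,(z,z)}{2(c\tau+d)}\Bigr)\rho_\Lambda(\gamma)\Phi_\Lambda(\tau,z).
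\]
\end{prop}

\begin{proof}
For $n=0$ the series is zero. In general, contraction with the pairing on $\V$ defines a Laplacian $\Delta$ on $R(X)$. By Section 2.2 it obeys the same rules as the Laplacian in $n+2$ variables. In particular an element of degree $j$ is determined linearly by its class modulo $(z,z)$ and its Laplacian. Term by term, $\Delta\Phi=4\pi i\,\partial_\tau\Phi$. So Proposition \ref{one} and induction on the degree give convergence. The displayed transformation preserves this heat equation. Hence the difference between $\Phi_\Lambda$ and its transform solves the heat equation, and it vanishes modulo $(z,z)$. By induction on the degree it is zero.
\end{proof}

\section{Main results}

\subsection{Proof of Theorem \ref{A}}

Let $r\ge2$. The law \eqref{law} holds formally for the Siegel parabolic subgroup, directly from \eqref{Phi}. Write $\tau=\left(\begin{smallmatrix}\tau_1&\zeta\\ \zeta^t&\tau'\end{smallmatrix}\right)$ with $\zeta=(\zeta_2,\dots,\zeta_r)$. We check \eqref{law} for the copy of $Mp_2(\Z)$ acting on $\tau_1$.

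Fix $\mathbf x'=(x_2,\dots,x_r)$, with positive definite span $U$ and moment matrix $T'$. For given $T'$ only finitely many $\Gamma$-orbits contribute. Over $X_U$ the motive $\V$ is the orthogonal sum of the constant motive $U$ and the motive attached to $V'=V\cap U^\perp$. Put $w=z_1+\sum_{a\ge2}\zeta_ax_a$, and decompose $w=w_U+w'$ accordingly. The terms of \eqref{Phi} with this $\mathbf x'$ add up to the pushforward from $X_U$ of
\[
(-\kappa)^{r-1-\dim U}\,\e\Bigl(\operatorname{tr}T'\tau'+\sum_{a\ge2}(x_a,z_a)\Bigr)\sum_i\theta_U(\tau_1,w_U;\varphi_i)\,\Phi_{V'}(\tau_1,w';\varphi_i').
\]
Here $\varphi(\,\cdot\,,\mathbf x')=\sum\varphi_i\otimes\varphi_i'$, the series $\theta_U$ is the Jacobi theta series of $U$, and $\Phi_{V'}$ is the genus one series of $X_U$.

With $J=c\tau_1+d$, an element of $Mp_2(\Z)$ acts by
\[
\zeta\mapsto\zeta/J,\quad\tau'\mapsto\tau'-c\,\zeta^t\zeta/J,\quad z_1\mapsto z_1/J,\quad z_a\mapsto z_a-c\,\zeta_az_1/J\quad(a\ge2).
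\]
Thus $w\mapsto w/J$. By Proposition \ref{jacobi} and the transformation law of $\theta_U$, the sum over $i$ transforms by the Weil representation of $V$, with the factor $J^{1+n/2}\e(c(w,w)/2J)$. Now
\[
\tfrac12(w,w)=\tfrac12(z_1,z_1)+\sum_{a\ge2}\zeta_a(x_a,z_1)+\zeta T'\zeta^t.
\]
The first term is zero in $\bar R$, and the other two cancel the change in the exponential in front. So every Fourier--Jacobi coefficient of $\Phi_\lambda$ converges and satisfies \eqref{law} under the Jacobi group.

The theorem of \cite{BR} says that a formal series of Jacobi forms whose Fourier coefficients are symmetric under $GL_r(\Z)$ is a Siegel modular form. It applies to scalar weights in $\frac12\Z$ and types with finite image, and we reduce to that case. Apply a functional to the coefficients of $\Phi_\lambda$. Pair the result with a Siegel modular form $G$ of weight $S_\lambda^\vee\otimes\det^l$ and any type with finite image. The pairing has scalar weight, so it is modular. For large $l$ the components of such $G$ span $S_\lambda(\C^r)^\vee$ at any given point, by ampleness of the Hodge line bundle on the Satake compactification at level three. Cramer's rule now gives a holomorphic modular form with the same pairings as $\Phi_\lambda$. Its expansion is supported on $T\ge0$ by Koecher's principle. It equals $\Phi_\lambda$, because formal series with such support and bounded denominators form an integral domain.

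Finally, if $\lambda_r>0$ and $\mathbf x$ has rank less than $r$, then the $\lambda$-component of the term of $\mathbf x$ is zero. This holds for every $\varphi$, so $\Phi_\lambda$ is a cusp form. \qed

\medskip
From now on $r=2$, $n\ge2$ and $\lambda=(a,b)$ with $b>0$. Let $M_\lambda$ be the space of holomorphic cusp forms of weight $S_\lambda\otimes\det^{1+n/2}$ and all levels. It is the direct sum, with multiplicities, of the finite parts of the cuspidal representations $\pi$ whose archimedean component is the lowest weight module of this weight. That module is a theta lift from the \emph{positive definite} real space of dimension $n+2$ \cite{KV}. The map $\varphi\mapsto\Phi_\lambda(\varphi)$ commutes with $Mp_4(\Z)$ by Theorem \ref{A}, and with the rational Siegel parabolic by \eqref{Phi}. These generate a dense subgroup of $Mp_4(\A_f)$, so
\begin{equation}\label{equiv}
\Phi_\lambda:S(V(\A_f)^2)\longrightarrow M_\lambda\otimes\varinjlim CH^2(X,\V_\lambda)
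\end{equation}
is $Mp_4(\A_f)$-equivariant. Both remaining proofs rest on the fact that no positive definite rational space is isomorphic to $V$ at all finite places: the two signatures would have to agree modulo $8$.

\subsection{Proof of Theorem \ref{B}}

Here $V$ is split of dimension five and $SO(V)=PGSp_4$. After a positive rescaling of the additive character we may assume that $V$ has trivial discriminant. We use the adelic Siegel threefolds. On each component the special cycles are those of Section 2.3 for a translate of $\varphi$, and \eqref{equiv} is then also equivariant for $SO(V)(\A_f)$, as in \cite[\S5]{Ku1}.

We recall what we need about $Mp_4$ from \cite{GS,GI1,GI2}. Local theta lifting is a bijection between genuine irreducible representations and irreducible representations of the groups $SO(V')$, where $V'$ has dimension five and trivial discriminant. It transports parameters $\phi_v$ and characters $\eta_v$ of their component groups. The value $\eta_v(-1)$ is the Hasse invariant of $V'$, normalized to be $1$ for the split space. A cuspidal representation $\pi$ has a global Arthur parameter $\phi$ of degree four. If $\phi$ is generic, then $\pi$ has multiplicity one and
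\begin{equation}\label{sign}
\prod_v\eta_v(-1)=\epsilon(\tfrac12,\phi).
\end{equation}

Let $\pi$ contribute to $M_\lambda$. Its infinitesimal character is $\{\pm(a+\frac32),\pm(b+\frac12)\}$. Since $a>b>0$, no two entries differ by one, so $\phi$ is generic. Its constituents are regular, algebraic and self-dual, hence tempered at every prime \cite{Ca}. So the maximal $\pi_p$-isotypic quotient of $S(V_p^2)$ is $\pi_p\otimes\sigma_p$, with $\sigma_p$ zero or irreducible \cite[Thm.~8.1]{GS}, \cite{GT}.

The $\pi$-component of \eqref{equiv} is therefore given by an equivariant map $\sigma_f=\bigotimes'\sigma_p\to\mathcal Z_\lambda$. The images of these maps span $\mathcal Z_\lambda$, because the special cycles are the Fourier coefficients of \eqref{equiv}. Each $\pi$ occurs once, and different $\pi$ give different $\sigma_f$. So $\mathcal Z_\lambda$ is semisimple and multiplicity free.

If $\sigma_f\ne0$, then $\eta_p(-1)=1$ for all $p$, since $V_p$ is split. At infinity the space is positive definite, so $\eta_\infty(-1)=-1$. By \eqref{sign}, $\epsilon(\frac12,\phi)=-1$. Finally, the two discrete series of $PGSp_4(\mathbb R)$ with parameter $\phi_\infty$ realize both characters of the component group that are trivial on $-1$. By Arthur's multiplicity formula \cite{Ar}, one of them completes $\sigma_f$ to a discrete automorphic representation. It is tempered at infinity and hence cuspidal, and its spinor $L$-function is $L(s,\phi)$. \qed

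\subsection{Proof of Theorem \ref{C}}

Now $V$ has dimension four, and its discriminant character $\chi$ is that of a real quadratic field $K$. Suppose that \eqref{equiv} is nonzero. Then some cuspidal representation $\pi$ of $Sp_4(\A)$ contributing to $M_\lambda$ has $\pi_p$ a quotient of $S(V_p^2)$ for every $p$. For almost all $p$, the Satake parameter of $\pi_p$ in $SO_5(\C)$ then has $\chi(p)$ as an eigenvalue \cite{Ra}. All $L$-functions below are partial. We claim that the standard $L$-function $L(s,\pi,\chi)$ has a pole at $s=1$.

Extend $\pi$ to a unitary cuspidal representation of $GSp_4(\A)$ with central character $\omega$. Let $\Pi$ be its isobaric transfer to $GL_4$ \cite{Ar,GeT}. If $\Pi$ is cuspidal, then $L(s,\Pi,\wedge^2\otimes\omega^{-1})$ has a pole at $1$. The archimedean exponents of $\Pi$ have real parts $\pm\frac12(a+b+1)$ and $\pm\frac12(a-b+1)$, which are distinct. A semisimple element of $GSp_4(\C)$ whose image in $SO_5(\C)$ has eigenvalue $-1$ is conjugate to its negative. So $\Pi\simeq\Pi\otimes\chi$ by strong multiplicity one.

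Since the exponents are distinct, twisting by $\chi$ fixes every cuspidal summand of $\Pi$. A summand of degree one cannot be fixed. A fixed summand of degree two is induced from a Hecke character of $K$, whose two exponents have the same real part; this is also impossible. So $\Pi$ is cuspidal. It is induced from a unitary cuspidal representation $\Pi_0$ of $GL_2$ over $K$ \cite{AC}, with central character $\omega_0$, say. For $\delta\in\{1,\chi\}$ we have
\begin{equation}\label{asai}
L(s,\delta)L(s,\pi,\delta)=L(s,\Pi,\wedge^2\otimes\omega^{-1}\delta)=L(s,\omega_0\omega_K^{-1})\,L(s,\operatorname{As}\Pi_0\otimes\omega^{-1}\chi\delta),
\end{equation}
where $\omega_K=\omega\circ N_{K/\Q}$. The product of the two Asai factors is $L(s,\Pi_0\times\Pi_0'\otimes\omega_K^{-1})$, where $\Pi_0'$ is the Galois conjugate. This is finite at $1$: by the distinctness of the exponents, $\Pi_0'$ is not a twist of $\Pi_0^\vee$. Neither Asai factor vanishes at $1$ \cite{Sh}, so both are finite and nonzero there. Taking $\delta=1$ in \eqref{asai} shows that $L(s,\omega_0\omega_K^{-1})$ has a pole at $1$. Taking $\delta=\chi$ now proves the claim.

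By Kudla and Rallis \cite[Thm.~7.2.5]{KR}, this pole implies that $\pi$ has a nonzero global theta lift to the orthogonal group of a rational space $V'$ of dimension four and discriminant character $\chi$. Replacing $V'$ by its negative if necessary, we find that $\pi_v$ is a quotient of the Weil representation of $V'_v$ at every place $v$. For a representation of $Sp_4(\Q_v)$, the dimensions of first occurrence in two different even Witt towers with the same discriminant character add up to at least $12$ \cite{SZ}. So $\pi_v$ occurs for at most one such space of dimension four. Hence $V'_p\simeq V_p$ for all $p$, while $V'$ is positive definite. This is impossible, and so \eqref{equiv} is zero. \qed

\subsection{Examples}

I. Let $X$ be a compact Shimura curve, $r=1$ and $\lambda=(1)$. The special cycles are Heegner cycles in $CH^2(A)$ of the kind considered in \cite{Sr}. By Theorem \ref{A} they are the coefficients of a cusp form of weight $5/2$. So the principal part of a weakly holomorphic form of weight $-1/2$ and dual type gives a relation among them. By the localization sequence, this relation is the boundary of an element of $CH^2(A_\eta,1)\otimes\C$, where $A_\eta$ is the generic fibre.

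\medskip\noindent
II. Let $X$ be a Hilbert modular surface and $\lambda=(1,1)$, so that $\V_\lambda=\bigwedge^2\V$. For positive definite $T$, each pair $\mathbf x$ with $Q(\mathbf x)=T$ determines a CM point and two divisor classes on the fibre over it. Theorem \ref{C} says that
\[
\sum_{Q(\mathbf x)=T,\ \mathbf x\bmod\Gamma}\varphi(\mathbf x)\,(x_1\times x_2-x_2\times x_1)=0\qquad\text{in }CH^4(A\times_XA)\otimes\C.
\]
On a Siegel threefold the same sums are cycles lying over modular and Shimura curves. By Theorem \ref{A} they are the coefficients of a scalar Siegel cusp form of genus two and weight $7/2$.

\end{document}
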